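# Unipotent classes of height $h$ and strata for an elliptic curve

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Fix an algebraically closed field $k$ of characteristic $p\ge0$ and a connected reductive $k$-group $G$, with Lie algebra $\mathfrak g$, root system $R$ and Weyl group $W$. When $p$ is bad, $G$ may have more unipotent classes than in characteristic $0$, and $\mathfrak g$ may have still more nilpotent orbits. Lusztig [L09] described both sets by truncated induction of Weyl group representations: one induction suffices for $G$, while for $\mathfrak g$ it must be iterated. The first description is what makes the set of strata of $G$ [L15], and the set of rigid strata [L23], independent of $p$.

We show that these two classifications are the ends of one family, indexed by formal groups, and that *the number of truncated inductions is the height of the formal group*. Height $2$ gives the classification of unipotent $G$-bundles on a supersingular elliptic curve. From it we deduce a theory of strata for $G$-bundles on an elliptic curve, independent of the curve and of $p$. The first step is a short finiteness theorem whose proof needs no classification, even for $\mathfrak g$ in bad characteristic.

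**0.2.** Let $F$ be a one-dimensional commutative formal group law over $k$. Finite-dimensional vector spaces with a nilpotent endomorphism $z$ form a tensor category, where $z$ acts on a tensor product by $F(z\otimes1,1\otimes z)$. This is the category of representations of an affine group scheme $\Gamma$.

Let $\mathcal N_F$ be the set of homomorphisms $x:\Gamma\to G$ which factor through the unipotent radical of some Borel subgroup, and let $\mathcal B_x$ be the variety of such Borel subgroups. Then $\mathcal N_F$ is an affine $G$-variety (2.3). We call its orbits *classes*.

If $p>0$, then $F$ is determined up to isomorphism by its height $h\in\{1,2,\dots,\infty\}$, and every height occurs [Ha78]. For $h=1$ we get the unipotent variety of $G$, and for $h=\infty$ the nilpotent cone of $\mathfrak g$.

**Theorem 0.3.** *Let $\mathcal N$ be $\mathcal N_F$ or the nilpotent cone of $\mathfrak g^*$. Then $G$ has finitely many orbits on $\mathcal N$, and $\dim Z_G(x)=\operatorname{rk}G+2\dim\mathcal B_x$ for all $x\in\mathcal N$.*

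For $G,\mathfrak g,\mathfrak g^*$ the statement is known. Finiteness for $G$ is due to Lusztig [L76], who used characters of finite groups; for the dimension formula see [S82]. For $\mathfrak g$ and $\mathfrak g^*$ in bad characteristic, finiteness was established type by type [He79], [HS85], [X14], with a computer for $E_7,E_8$. I know of no earlier uniform proof.

**0.4.** Let $X$ be the character group of a maximal torus, and let $D$ be a divisible abelian group. For $t\in\operatorname{Hom}(X,D)$ put $R_t=\{\alpha\in R:t(\alpha)=0\}$, and let $W_t$ be its Weyl group. Let $\mathcal S(R)\subset\operatorname{Irr}W$ be the set of Springer representations of nilpotent orbits, with trivial local system, in characteristic $0$. Put
$$\mathcal S_D(R)=\{j_{W_t}^W(E'):\ t\in\operatorname{Hom}(X,D),\ E'\in\mathcal S(R_t)\}.$$
Since $D$ is divisible, $X$ may be replaced by $\mathbb ZR$. So this set depends only on $R$ and $D$, and it is a product over the irreducible components of $R$. Transitivity of $j$ gives
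$$\mathcal S_{D\times D'}(R)=\bigcup_{t\in\operatorname{Hom}(X,D)}j_{W_t}^W\,\mathcal S_{D'}(R_t).\tag{a}$$
We write $\mathcal S_{p,h}$ for $\mathcal S_D$ with $D=(\mathbb Q_p/\mathbb Z_p)^h$, and $\mathcal S_{p,\infty}=\bigcup_h\mathcal S_{p,h}$.

In 3.2 we attach to each class $C\subset\mathcal N_F$ a representation $E_C\in\operatorname{Irr}W$.

**Theorem 0.5.** *Let $p>0$ and let $F$ have height $h$. Then $C\mapsto E_C$ is a bijection from the set of classes in $\mathcal N_F$ onto $\mathcal S_{p,h}(R)$.*

The cases $h=1,\infty$ are due to Lusztig [L09], who relies on work of Spaltenstein and others. We use these two cases, so the proof of 0.5, unlike that of 0.3, involves case distinctions.

The answer is made explicit in 4.2 and §5. In types $B,C,D$ with $p=2$, any two heights give different answers in large rank. For example, $Sp_{10}$ has $31$ classes at height $1$, $35$ at height $2$, and $36$ at all greater heights.

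**0.6.** Let $\mathcal E$ be an elliptic curve over $k$. In 6.1 we attach to each semistable $G$-bundle $x$ of degree $0$ on $\mathcal E$ a representation $\rho_x\in\operatorname{Irr}W$. The fibres of $x\mapsto\rho_x$ are called *strata*. For semisimple $G$, a stratum is called *rigid* if it contains only finitely many isomorphism classes.

**Theorem 0.7.** *The strata are indexed by $\mathcal S_{(\mathbb Q/\mathbb Z)^2}(R)$, and $\dim\operatorname{Aut}(x)=\operatorname{rk}G+2b_{\rho_x}$. For semisimple $G$, a stratum is rigid if and only if its representation is not obtained by truncated induction from a stratum of a proper Levi subgroup. In particular, the sets of strata and of rigid strata depend neither on $\mathcal E$ nor on $p$.*

Lusztig's strata of $G$ itself are indexed by $\mathcal S_{\mathbb Q/\mathbb Z}(R)$.

**0.8.** Springer theory for elliptic curves was introduced in [BN15]. The Jordan decomposition of bundles and their Tannakian description are in [FGL]. That paper identifies unipotent bundles with unipotent elements when $p=0$ or $\mathcal E$ is ordinary, and it records from [GS] that such an identification can fail for supersingular curves. Spaces of homomorphisms from the dual of a formal group to $G$ also occur in [De]. The shape of 0.5 recalls the character theory of [HKR].

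Lemma 1.2 adapts the argument of Mirković and Vilonen for weight functors [MV07]. Orthogonal decompositions like the one in 1.4 appear in [RR16], [Gu18]. Subsections 3.1–3.4 adapt [BM83], [Jo84] to $\mathcal N_F$, and 6.3 follows the argument of [L23, §1].

**0.9.** *Notation.* Let $B=TU$ be a Borel subgroup, and put $\mathcal B=G/B$, $r=\dim T$, $N=\dim U$. Let $l$ be the length function on $W$. Let $G_t\supset T$ be the connected reductive subgroup with root system $R_t$, and put $U_t=U\cap G_t$. Sheaves and representations of $W$ are over $\bar{\mathbb Q}_\ell$, $\ell\ne p$. Intersection complexes $IC$ are normalized to be perverse.

Let $S=\bigoplus S_i$ be the symmetric algebra of $X\otimes\bar{\mathbb Q}_\ell$. For $E\in\operatorname{Irr}W$, let $b_E$ be the least $i$ such that $E$ occurs in $S_i$. Suppose that $W'\subset W$ is a reflection subgroup and that $E'\in\operatorname{Irr}W'$ occurs exactly once in $S_{b_{E'}}$. Then this copy generates an irreducible $W$-module $j_{W'}^W(E')$. It has the same $b$ and again occurs exactly once in that degree [LS79].

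## 1. Finiteness

**1.1.** Let $\eta:\mathbb G_m\to T$ be the sum of the positive coroots. Let $\mathcal N^+$ be a closed $B$-stable subvariety of a finite-dimensional $G$-module, with $\mathcal N^+\cong\mathbb A^N$. Put $\mathcal N=G\mathcal N^+$, a closed irreducible subvariety. We assume:

(i) For $x\in\mathcal N$, the limit $\lim_{c\to0}\eta(c)x$ exists if and only if $x\in\mathcal N^+$, and it is then $0$.

(ii) For $w\in W$, the set $\mathcal N^+\cap w\mathcal N^+$ is irreducible of dimension $N-l(w)$.

Let $\pi:\tilde{\mathcal N}=G\times^B\mathcal N^+\to\mathcal N$ be the natural proper map. Put $\mathcal B_x=\pi^{-1}(x)$ and $d_x=\dim\mathcal B_x$.

The assumptions hold for $\mathcal N^+=(\operatorname{Lie}B)^\perp\subset\mathfrak g^*$. Indeed, (ii) is clear. A limit $x_0$ as in (i) is fixed by $T$, so $T$ has a fixed point on $\mathcal B_{x_0}$. Hence $x_0$ lies in some $w\mathcal N^+$, so $x_0=0$, and (i) follows.

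By (ii), $\tilde{\mathcal N}\times_{\mathcal N}\tilde{\mathcal N}$ has $|W|$ irreducible components, all of dimension $2N$. So if $Y\subset\mathcal N$ is $G$-stable and locally closed, and $d_x=d$ on $Y$, then
$$\dim Y+2d\le2N,\qquad\dim(Y\cap\mathcal N^+)=\dim Y+d-N.\tag{a}$$
Cutting an arbitrary $G$-stable constructible set $Y$ into such pieces, we get
$$\dim(Y\cap\mathcal N^+)\le\tfrac12\dim Y.\tag{b}$$

Put $K=\pi_*\bar{\mathbb Q}_\ell$. By (a), $\pi$ is semismall. Hence $K[2N]$ is a self-dual semisimple perverse sheaf. Its endomorphism algebra is the top Borel–Moore homology of $\tilde{\mathcal N}\times_{\mathcal N}\tilde{\mathcal N}$, so
$$\dim\operatorname{End}K=|W|.\tag{c}$$

**Lemma 1.2.** *If $M$ is a $G$-equivariant perverse sheaf on $\mathcal N$, then $H_c^i(\mathcal N^+,M)=0$ for $i\ne0$.*

The support of $\mathcal H^jM$ is $G$-stable of dimension $\le-j$. By 1.1(b), $H_c^a(\mathcal N^+,\mathcal H^jM)=0$ for $a>-j$. This gives the vanishing for $i>0$.

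Let $w_0$ be the longest element of $W$. By 1.1(i), $0$ is the only fixed point of $\eta$ in $\mathcal N$. Its attracting set is $\mathcal N^+$, and its repelling set is $\mathcal N^-=w_0\mathcal N^+$. Braden's theorem [Br03, Theorem 1] identifies the compactly supported cohomology of the $*$-restriction of $M$ to $\mathcal N^+$ with the cohomology of its $!$-restriction to $\mathcal N^-$. Thus $H_c^i(\mathcal N^+,M)$ is dual to $H_c^{-i}(\mathcal N^-,\mathbb DM)$, where $\mathbb D$ is Verdier duality. The first step, applied to $\mathbb DM$, now gives the vanishing for $i<0$.

**Lemma 1.3.** *Let $M$ be a simple $G$-equivariant perverse sheaf on $\mathcal N$ which is not a summand of $K[2N]$. Then $\operatorname{Hom}(M,K[i])=0=\operatorname{Hom}(K,M[i])$ for all $i$.*

By 1.2, the direct image with compact supports of $\pi^*M$ under $\tilde{\mathcal N}\to\mathcal B$ is a sheaf in degree $0$. It is equivariant and $B$ is connected, so it is constant. Adjunction and duality on the smooth variety $\tilde{\mathcal N}$ give
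$$\operatorname{Hom}(M,K[i])^*=H_c^{4N-i}(\tilde{\mathcal N},\pi^*M)=H^{4N-i}(\mathcal B)\otimes H_c^0(\mathcal N^+,M).$$
For $i=2N$ the left side is zero, while $H^{2N}(\mathcal B)\neq0$. Hence $H_c^0(\mathcal N^+,M)=0$, and the left side is zero for every $i$. The second equality follows by applying the first to $\mathbb DM$.

**Theorem 1.4.** *For every closed irreducible $G$-stable subset $Y\subset\mathcal N$, the complex $IC(Y)$ is a summand of $K[2N]$. Consequently $G$ has finitely many orbits on $\mathcal N$, and the orbit of $x$ has dimension $2N-2d_x$.*

Let $\mathcal D$ be the category of bounded constructible complexes on $\mathcal N$ whose perverse composition factors are all equivariant. Let $\mathcal D_1\subset\mathcal D$ consist of the complexes all of whose factors are summands of $K[2N]$. Let $\mathcal D_2$ consist of those with no such factor. By 1.3 there are no nonzero morphisms, of any degree and in either direction, between $\mathcal D_1$ and $\mathcal D_2$. By induction on the number of factors, every object of $\mathcal D$ is the direct sum of an object of $\mathcal D_1$ and an object of $\mathcal D_2$.

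The constant sheaf on $\mathcal N$ belongs to $\mathcal D$. It is indecomposable because $\mathcal N$ is connected, and it has a nonzero morphism to $K$. Hence it belongs to $\mathcal D_1$. It also has a nonzero morphism to $IC(Y)[-\dim Y]$. So $IC(Y)\notin\mathcal D_2$, which is the first assertion.

There are therefore finitely many $Y$, and in particular finitely many orbit closures. If $C$ is the orbit of $x$, then $IC(\bar C)$ contributes to the stalk of $K$ at $x$, so that $H^{2N-\dim C}(\mathcal B_x)\ne0$. Thus $2d_x\ge2N-\dim C$, and 1.1(a) gives equality.

## 2. The variety attached to a formal group

**2.1.** We shall need to vary $F$. Let $\mathcal O$ be either $k$ or a complete discrete valuation ring, with maximal ideal $\mathfrak m$. Let $F$ be a formal group law over $\mathcal O$. Let $\mathcal P$ be the set of monic polynomials in $\mathcal O[z]$ congruent to a power of $z$ modulo $\mathfrak m$. Put
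$$\Lambda=\varinjlim_{f\in\mathcal P}\operatorname{Hom}_{\mathcal O}(\mathcal O[[z]]/f,\mathcal O).$$
This is a flat commutative Hopf algebra. Its coproduct is dual to the product of power series, and its product is dual to $z\mapsto F(z_1,z_2)$. The latter is defined because the characteristic polynomial of $F(z_1,z_2)$ on $\mathcal O[[z_1]]/f_1\otimes\mathcal O[[z_2]]/f_2$ lies in $\mathcal P$.

Put $\Gamma=\operatorname{Spec}\Lambda$, and let $A$ be an $\mathcal O$-algebra. A $\Gamma_A$-module is an $A$-module with an endomorphism $z$ such that each element is killed by some $f\in\mathcal P$. Tensor products are formed as in 0.2. The character group of $\Gamma$ is $F(\mathfrak m)$, the set $\mathfrak m$ with the group law $F$. We show:

(a) *For a $\Gamma_A$-module $M$, evaluation at $z$ is a bijection from the $1$-cocycles $Z^1(\Gamma_A,M)\subset M\otimes\Lambda$ to $M$. Moreover $H^2(\Gamma_A,M)=0$.*

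A cocycle is the same as a module structure on $M\oplus A$ which extends that of $M$ and is trivial on the quotient $A$. Such a structure amounts to an arbitrary choice of $z(0,1)\in M$. This proves the first assertion and shows that $H^1(\Gamma_A,M)=M/zM$. The coinduced module $I=M\otimes\Lambda$ contains $M$ and has no higher cohomology. Hence $zI=I$, and $H^2(\Gamma_A,M)=H^1(\Gamma_A,I/M)=0$.

**2.2.** Regard $G,B,T$ as split group schemes over $\mathcal O$. Number the positive roots $\alpha_1,\dots,\alpha_N$ by decreasing height. The decomposition $B=U_{\alpha_1}\cdots U_{\alpha_N}T$ defines coordinate functions $u_\alpha$ on $B$.

Fix a homomorphism $t:\Gamma\to T$, that is, an element of $\operatorname{Hom}(X,F(\mathfrak m))$. Let $\mathcal X_t(A)$ be the set of homomorphisms $x:\Gamma_A\to B_A$ lifting $t$. Put $x_\alpha=(x^*u_\alpha)(z)\in A$. We show:

(a) *The map $x\mapsto(x_\alpha)$ is a bijection $\mathcal X_t(A)\to A^N$. If $U'\subset U$ is the product of the root subgroups in a closed set of roots, the homomorphisms into $TU'$ form the corresponding coordinate subspace.*

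The subgroups $U_i=U_{\alpha_1}\cdots U_{\alpha_i}$ are normal in $B$. The map $B/U_{i-1}\to B/U_i$ has kernel $\mathbb G_a$ and has a section as a map of schemes. So the obstruction to lifting a homomorphism $\Gamma_A\to B/U_i$ lies in a group $H^2(\Gamma_A,M)$ with $M$ free of rank one. The lifts, if any exist, form a torsor under $Z^1(\Gamma_A,M)$ [DG70, II, §3]. Changing a lift by a cocycle $c$ adds $c$ to $x^*u_{\alpha_i}$. By 2.1(a), there is exactly one lift with any given value of $x_{\alpha_i}$. The same argument applies to $TU'$, and (a) follows.

Thus $\mathcal X_t$ is an affine space over $\mathcal O$ with an action of $B$. The torus $T$ acts on it linearly, with the positive roots as weights.

Choose a faithful $G$-module $V$ over $\mathbb Z$ such that every $u_\alpha$ is the restriction of a matrix coefficient of $V$. For a homomorphism $x$ to $G$, let $x_V$ be the resulting action of $z$ on $V$. It determines $x$, and each $x_\alpha$ is a linear function of $x_V$. Hence $x\mapsto x_V$ is a $B$-equivariant closed embedding $\mathcal X_t\to\operatorname{End}(V)$.

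**2.3.** Now let $\mathcal O=k$, so that $\Gamma$ has no nontrivial character. Put $U_F=\mathcal X_0=\operatorname{Hom}(\Gamma,U)$. Then $\mathcal N_F=GU_F\subset\operatorname{End}(V)$.

We check the assumptions of 1.1 for $\mathcal N^+=U_F$. Suppose that $x_V$ has a limit under $\eta$. Then $\Gamma$ preserves the filtration of $V$ defined by $\eta$. So $x$ factors through the scheme-theoretic stabilizer of this filtration in $G$, which is $B$. Hence $x$ factors through $U$, and the limit is $0$. This gives (i). Condition (ii) follows from 2.2(a), applied to $U\cap wUw^{-1}$. Theorem 0.3 now follows from 1.4.

For the multiplicative law, $1+x_V$ is the action of a unipotent element of $G$. For the additive law, $x_V$ is the action of a nilpotent element of $\mathfrak g$. So we recover the two usual cones.

The map $G\to G_{ad}$ induces a bijection on $\mathcal N_F$ which preserves the varieties $\mathcal B_x$. Indeed, it is an isomorphism on $U$, and there is no nontrivial homomorphism from $\Gamma$ to the centre.

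## 3. Springer representations

**3.1.** Let $\mathcal N=\mathcal N_F$. The algebra $\operatorname{End}K$ acts on $H_G^*(\mathcal N,K)=H_B^*(U_F)=S$.

Let $P\supset B$ be a parabolic subgroup with Levi subgroup $L\supset T$. We use the index $L$ for objects defined for $L$. Put $\mathcal N_P=PU_F$. The projection $P\to L$ induces $\mathrm{pr}:\mathcal N_P\to\mathcal N_L$. This map is given by the limit under a central cocharacter of $L$, and $\mathrm{pr}^{-1}((U\cap L)_F)=U_F$.

Pull back from $\mathcal N_L/L$ to $\mathcal N_P/P$ and push forward to $\mathcal N/G$. By proper base change this functor takes $K_L$ to $K$. We obtain a homomorphism $\operatorname{End}K_L\to\operatorname{End}K$, compatible with the actions on $S$. We show:

(a) *The action on $S$ identifies $\operatorname{End}K$ with $\bar{\mathbb Q}_\ell[W]$.*

By 1.1(c), it is enough to show that each simple reflection is the action of some endomorphism of $K$. By the preceding paragraph we may assume that $R=\{\pm\alpha\}$.

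In this case $\pi$ is bijective away from $0$ and $\pi^{-1}(0)=\mathbb P^1$. So $K[2]=IC(\mathcal N)\oplus IC(0)$. This splits $S$ into two $S^W$-submodules. The first contains $1$. The second is generated by the class of the zero section, which is $\alpha$ up to sign. They are therefore $S^W$ and $\alpha S^W$. The endomorphism equal to $1$ on the first summand and $-1$ on the second acts as the reflection. This proves (a).

**3.2.** For a class $C$ put $d_C=d_x$, where $x\in C$. We have
$$K[2N]=\bigoplus_{C,\mathcal L}IC(C,\mathcal L)\otimes E_{C,\mathcal L},$$
where $\mathcal L$ runs over the irreducible equivariant local systems on $C$. By 3.1(a), the nonzero $E_{C,\mathcal L}$ are the irreducible $W$-modules, each occurring once. By 1.4, the module $E_C:=E_{C,\bar{\mathbb Q}_\ell}$ is nonzero. Thus $C\mapsto E_C$ is injective. We denote its image by $\operatorname{Spr}_F(G)$.

The group $H^j_G(IC(C,\mathcal L))$ vanishes for $j<-\dim C$, and it equals $H^0(C,\mathcal L)$ for $j=-\dim C$. Taking equivariant cohomology of $K$, we find:

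(a) *We have $b_{E_C}=d_C$, and $E_C$ occurs once in $S_{d_C}$. If $\mathcal L$ is nontrivial and $E_{C,\mathcal L}\ne0$, then $b_{E_{C,\mathcal L}}>d_C$.*

Taking the stalk at $x\in C$, we find $H^{2d_C}(\mathcal B_x)=\bigoplus_{\mathcal L}\mathcal L_x\otimes E_{C,\mathcal L}$. So $E_C$ is the space of $Z_G(x)$-invariants in $H^{2d_C}(\mathcal B_x)$. By (a), it is also the image of $H^{2d_C}(\mathcal B)\to H^{2d_C}(\mathcal B_x)$. For $G$ and $\mathfrak g$ this is the description of the Springer representation given in [L09, 2.3].

It follows that $\operatorname{Spr}_F(G)$ is unchanged by central isogenies, by isomorphisms of $F$, and by extensions of $k$. It is compatible with products of groups.

**3.3.** A closed irreducible $T$-stable subvariety $Y\subset U_F$ of codimension $d$ has an equivariant class $[Y]\in S_d$. This class is nonzero, since the weights of $U_F$ lie in an open half-space. We show:

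(a) *Assume that $Y$ is $B$-stable and that $\dim GY\le2N-2d$. Let $C$ be the open class in $GY$. Then $d_C=d$ and $[Y]\in E_C\subset S_d$.*

By 1.1(b) we have $\dim C=2N-2d$. Let $i:\bar C\to\mathcal N$ be the inclusion. The class of $G\times^BY$ comes from $H_G^{2d}(\bar C,i^!K)$. The summand indexed by $(C',\mathcal L')$ contributes $H_G^{-\dim C}(\bar C,i^!IC(C',\mathcal L'))$.

If $C'\not\subset\bar C$, this group vanishes because the complex lies in perverse degrees $\ge1$. If $C'\subset\bar C$, it vanishes unless $C'=C$ and $\mathcal L'$ is trivial. This proves (a).

Every class $C$ arises in this way, since $\dim(C\cap U_F)=N-d_C$ by 1.1(a).

**Lemma 3.4.** *Let $L$ be as in 3.1. If $E_{C',\mathcal L'}\in\operatorname{Irr}W_L$ occurs in $E_C|_{W_L}$, then so does $E_{C'}$, and $C'\subset\bar C$.*

Let $x\in C$. For a class $C'\subset\mathcal N_L$ put
$$\mathcal Q_{C'}=\{gP:g^{-1}x\in\mathrm{pr}^{-1}(C')\}.$$
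These sets partition the image of $\mathcal B_x$ in $G/P$. The fibres of $\mathcal B_x$ over $\mathcal Q_{C'}$ have dimension $d_{C'}$. Hence $\dim\mathcal Q_{C'}\le c:=d_C-d_{C'}$.

The induced partition of $\mathcal B_x$ gives a filtration of $H^{2d_C}(\mathcal B_x)$, stable under $W_L\times Z_G(x)$, with quotients
$$\bigoplus_{\mathcal L'}H_c^{2c}(\mathcal Q_{C'},\mathcal L')\otimes E_{C',\mathcal L'}.$$
Here the connecting maps vanish, because top cohomology has a basis indexed by the irreducible components of top dimension.

If $E_{C',\mathcal L'}$ occurs in $E_C$, then $\mathcal Q_{C'}$ is nonempty of dimension $c$. So $H_c^{2c}(\mathcal Q_{C'},\bar{\mathbb Q}_\ell)$ is a nonzero permutation representation of $Z_G(x)$. It has nonzero invariants, and hence $E_{C'}$ occurs in $E_C$. Finally $C'\subset\bar C$, since $\mathrm{pr}$ is a limit of conjugations.

**Proposition 3.5.** *Let $\mathcal O$ be a complete discrete valuation ring with residue field $k$ and fraction field $\mathbf K$. Let $\tilde F$ be a law over $\mathcal O$ reducing to $F$, and let $t\in\operatorname{Hom}(X,\tilde F(\mathfrak m))$. Assume that $t=0$ or that $\mathbf K$ has characteristic $0$. Then*
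$$j_{W_t}^W\operatorname{Spr}_{\tilde F}(G_t)\subset\operatorname{Spr}_F(G),$$
*where the left side is formed over $\bar{\mathbf K}$.*

Over $\bar{\mathbf K}$, decompose a $\Gamma$-module into generalized eigenspaces of $z$. On the one with eigenvalue $a$, write $z=\tilde F(a,z')$ with $z'$ nilpotent. This gives $\Gamma_{\bar{\mathbf K}}=\Delta\times\Gamma'$. Here $\Delta$ is diagonalizable, and $\Gamma'$ is the group attached in 0.2 to $\tilde F$ over the field $\bar{\mathbf K}$.

The lifts of $t$ to homomorphisms $\Delta\to B$ form a single $U$-orbit, and the stabilizer of $t$ is $U_t$. Hence
$$U\times^{U_t}(U_t)_{\tilde F}\longrightarrow(\mathcal X_t)_{\bar{\mathbf K}}$$
is a bijective morphism of smooth varieties. It is an isomorphism: this is trivial if $t=0$, and it follows from Zariski's main theorem in characteristic $0$.

Let $C'$ be a class for $G_t$, and put $d=d_{C'}$. By 3.3, choose $Y'\subset(U_t)_{\tilde F}$ of codimension $d$, stable under $TU_t$, with $G_tY'=\bar C'$. Then $0\ne[Y']\in E_{C'}$.

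The subvariety $Y=U\times^{U_t}Y'$ is $B$-stable of codimension $d$. Restricting to the fibre $(U_t)_{\tilde F}$ shows that $[Y]=[Y']$. The orbit of $(t,u)$, for $u\in C'$, is dense in $GY$. Its stabilizer contains $Z_{G_t}(u)$, which has dimension $r+2d$. So $\dim GY\le2N-2d$.

After a finite extension of $\mathcal O$ we may assume that $Y$ is defined over $\mathbf K$. Let $\mathcal Y$ be its closure in $\mathcal X_t$. The weight spaces of the coordinate ring of $\mathcal Y$ are free of finite rank over $\mathcal O$. Hence $[Y]=\sum m_i[Y_i]$, where the $Y_i\subset U_F$ are the components of the special fibre and the $m_i$ are their multiplicities. Each $Y_i$ is $B$-stable of codimension $d$.

The set $G\mathcal Y$ is closed and irreducible in $\operatorname{End}(V)_{\mathcal O}$, and its generic fibre has dimension $\le2N-2d$. So the same bound holds for its special fibre. By 3.3(a), $[Y_i]\in E_{C_i}$ for some class $C_i\subset\mathcal N_F$.

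Now $[Y']$ generates the irreducible $W$-module $j_{W_t}^W(E_{C'})$. This module is contained in $\sum_iE_{C_i}$, so it is isomorphic to some $E_{C_i}$.

**3.6.** Write $\operatorname{Spr}_a$ and $\operatorname{Spr}_m$ for the sets attached to the additive and multiplicative laws. We show:

(a) *If $p>0$ and $F$ has finite height $h$, then $\mathcal S_{p,h}(R)\subset\operatorname{Spr}_F(G)\subset\operatorname{Spr}_a(G)$.*

Lift $F$ to a law $\tilde F$ over the Witt vectors of $k$. Its torsion points over $\bar{\mathbf K}$ form a group $(\mathbb Q_p/\mathbb Z_p)^h$, and over $\bar{\mathbf K}$ it is isomorphic to the additive law [Ha78]. Any homomorphism from $X$ to this torsion group is defined over a finite extension of $\mathbf K$. So 3.5 gives the first inclusion.

For the second, apply 3.5 with $\mathcal O=k[[\epsilon]]$, $t=0$ and $\tilde F=\epsilon^{-1}F(\epsilon z_1,\epsilon z_2)$. This law is isomorphic to $F$ on the generic fibre and is additive on the special fibre.

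## 4. Classical groups in characteristic 2

**4.1.** A *bipartition* of $n$ is a pair of partitions $(\mu,\nu)$ with $|\mu|+|\nu|=n$. Following [L15], it has *excess* $(e,e')$ if
$$\nu_i\le\mu_i+e,\qquad\mu_{i+1}\le\nu_i+e'\qquad\text{for all }i\ge1.$$
In terms of column lengths this means that $\nu^*_{j+e}\le\mu^*_j$ and $\mu^*_{j+e'}\le\nu^*_j+1$ for all $j\ge1$.

Bipartitions index the irreducible representations $[\mu,\nu]$ of the Weyl group of type $B_n$ or $C_n$. The trivial one is $[(n),\emptyset]$, and
$$b_{[\mu,\nu]}=\sum(2i-2)\mu_i+\sum(2i-1)\nu_i.$$
In type $D_n$ we use only bipartitions of excess $(0,\infty)$. To such a bipartition we attach the constituents of the restriction of $[\mu,\nu]$. There is one if $\mu\ne\nu$ and there are two if $\mu=\nu$, and they have the same $b$ as $[\mu,\nu]$.

Truncated induction from a product of groups of types $B,C,D$ adds the bipartitions row by row, that is, it takes the union of their columns. The known sets correspond to the following excesses [L09, 1.1, 3.4–3.5]:

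| | $C_n$ | $B_n$ | $D_n$ |
|---|---|---|---|
| $\mathcal S(R)$ | $(1,1)$ | $(2,0)$ | $(0,2)$ |
| $\operatorname{Spr}_a$, $p=2$ | $(\infty,\infty)$ | $(2,\infty)$ | $(0,\infty)$ |

**Theorem 4.2.** *Let $p=2$, let $F$ have finite height $h$, and put $\delta=2^h$. For $R$ of type $C_n,B_n,D_n$, both $\mathcal S_{2,h}(R)$ and $\operatorname{Spr}_F(G)$ consist of the representations attached to the bipartitions of excess*
$$(e,e')=(\delta,\delta),\qquad(2,2\delta-2),\qquad(0,2\delta)$$
*respectively.*

By 3.6(a), it is enough to show that these representations lie in $\mathcal S_{2,h}(R)$ and that no other lies in $\operatorname{Spr}_F(G)$. We prove the first statement in 4.3 and the second in 4.4–4.7.

**4.3.** The group $(\mathbb Q_2/\mathbb Z_2)^h$ has $\delta$ elements killed by $2$. Sending the standard coordinate characters to these elements gives the subsystems $R_t$ of type
$$C_{n_1}\times\dots\times C_{n_\delta},\qquad D_{n_1}\times\dots\times D_{n_{\delta-1}}\times B_{n_\delta},\qquad D_{n_1}\times\dots\times D_{n_\delta}$$
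respectively, for arbitrary $n_c\ge0$ with sum $n$. Given a bipartition of excess $(e,e')$, we distribute its columns among $\delta$ bipartitions, indexed by $c=1,\dots,\delta$.

In types $C$ and $D$, give the $c$-th bipartition the columns $\mu_j^*,\nu_j^*$ with $j\equiv c\pmod\delta$. It has excess $(1,1)$ in type $C$ and $(0,2)$ in type $D$.

In type $B$, give it the columns $\mu_j^*$ with $j\equiv2c-1,2c$ and the columns $\nu_j^*$ with $j\equiv2c+1,2c+2\pmod{2\delta}$. The inequalities $\nu^*_{j+2}\le\mu^*_j$ and $\mu^*_{j+2\delta-2}\le\nu^*_j+1$ show that it has excess $(0,2)$ for $c<\delta$ and excess $(2,0)$ for $c=\delta$.

By 4.1, the given representation lies in $\mathcal S_{2,h}(R)$. (In type $D$ with $\mu=\nu$, both representations lie already in $\mathcal S(R)$.)

**4.4.** We may take $G$ to be symplectic or special orthogonal. Let $L=GL_m\times G'$ be a Levi subgroup, with $G'$ of the same kind as $G$. We show:

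(a) *Let $E\in\operatorname{Spr}_F(G)$ and $\sigma\in\operatorname{Irr}\mathfrak S_m$. Any constituent $E'$ of $\operatorname{Hom}_{\mathfrak S_m}(\sigma,E)$ with smallest $b$ lies in $\operatorname{Spr}_F(G')$.*

For $GL_m$, the variety $\mathcal N_F$ consists of the nilpotent matrices, and centralizers are connected. So $\sigma$ corresponds to a trivial local system. Write $E'=E_{C',\mathcal L'}$. By 3.4, $E_{C'}$ is also a constituent of $\operatorname{Hom}_{\mathfrak S_m}(\sigma,E)$. By 3.2(a) and minimality, $\mathcal L'$ is trivial. This proves (a).

Suppose now that $E\in\operatorname{Spr}_F(G)$ does not come from a bipartition of excess $(e,e')$. By 3.6(a) and 4.1, it comes from a bipartition $(\mu,\nu)$ such that, for some $i$, one of the following holds:

(I) $G$ has type $C$ and $\nu_i>\mu_i+e$.

(II) $\mu_{i+1}>\nu_i+e'$.

Apply (a) with $\sigma$ trivial and $m=\mu_1+\nu_1$. By Pieri's rule, $E'$ is obtained by deleting the first rows of $\mu$ and $\nu$. Likewise, with $\sigma$ the sign representation and $m=\mu_1^*+\nu_1^*$, it is obtained by deleting their first columns.

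Deleting rows, we may assume $i=1$. Then deleting columns, we may assume that $\mu=\emptyset$ in case (I) and that $\nu=\emptyset$ in case (II). The inequality persists throughout. In particular $\mu\ne\nu$ at each step, so the representations involved remain irreducible in type $D$.

Finally, restrict to the Weyl group of rank $\nu_1$ in case (I), and of rank $\mu_1+\mu_2$ in case (II). The constituent with smallest $b$ is $[\emptyset,(\nu_1)]$, respectively $[(\mu_1,\mu_2),\emptyset]$. By (a), we may therefore assume that $E=E_C$ is one of the following:

(I) $E=[\emptyset,(m)]$ in type $C$, with $m>\delta$. Here $d_C=m$, and we put $a=0$.

(II) $E=[(a,m),\emptyset]$, with $a\ge m>e'$. Here $d_C=2m$.

**4.5.** Let $L=GL_m\times G'$, with $G'$ of rank $a$. In both cases $E|_{W_L}$ contains the trivial representation, which corresponds to the open class of $\mathcal N_L$. Choose $y\in(U\cap L)_F$ in this class, with all simple root coordinates nonzero.

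By 3.4 we have $y\in\bar C$. Thus $\dim Z_G(y)\ge r+2d_C$, while $\dim Z_L(y)=r$. Decompose the reduced centralizer of $y$ according to the weights of the centre of $GL_m$. We see that
$$\dim Z_{U_P}(y)\ge d_C\tag{a}$$
for one of the two parabolic subgroups $P$ with Levi subgroup $L$. Here $U_P$ is the unipotent radical of $P$. We shall contradict (a).

Write the natural module as $I\oplus M\oplus I'$. Here $I,I'$ are totally singular of dimension $m$, the group $P$ stabilizes $I$, and $M$ is the natural module of $G'$. We also write $y$ for the action of $z$. It has a single Jordan block on $I'$.

Let $\bar z\in k[[z]]$ be the inverse of $z$ for $F$, and let $f\mapsto\bar f$ be the resulting involution of $k[[z]]$. Invariance of the bilinear form means that
$$(f(y)v,v')=(v,\bar f(y)v').$$
The series $z-\bar z$ is a unit times $F(z,z)$. So it has order $\delta$.

An element $g\in Z_{U_P}(y)$ is determined by its restriction to $I'$. This has the form $\xi\mapsto\xi+\phi\xi+\psi\xi$, where $\phi:I'\to M$ and $\psi:I'\to I$ commute with $y$. The map $g\mapsto\phi$ is a homomorphism. If $m_1$ is the size of the largest Jordan block of $y$ on $M$, then its image has dimension at most
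$$\dim\ker(y^m|_M)\le m+\dim M-m_1.\tag{b}$$
In case (I) the image is zero.

Let $g$ be in the kernel. The form $(\psi\xi,\xi')$ on $I'$ is symmetric in type $C$ and alternating in types $B,D$. Let $\xi_0$ be a cyclic vector of $I'$. Then
$$(\psi f(y)\xi_0,f'(y)\xi_0)=\tau(f\bar f')$$
for a linear form $\tau$ on $k[[z]]/z^m$, and $\tau$ determines $g$.

In type $C$ we have $\tau(z-\bar z)=0$. This condition is nontrivial since $m>\delta$. In types $B,D$ we have $\tau((z\bar z)^i)=0$ for all $i\ge0$, which gives $\lceil m/2\rceil$ independent conditions. Hence:

(c) *The kernel has dimension at most $m-1$ in type $C$, and at most $\lfloor m/2\rfloor$ in types $B,D$.*

**4.6.** Let $G$ have type $C$. In case (I), 4.5(c) contradicts 4.5(a).

In case (II), $y$ is triangular in the standard basis of $M$. Its entries just above the diagonal are, up to sign, its simple root coordinates. So $m_1=\dim M$. By 4.5(b),(c) we get $\dim Z_{U_P}(y)\le2m-1$, again contradicting 4.5(a).

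**4.7.** Let $G$ have type $B$ or $D$. Write $\dim M=2a+\kappa$ with $\kappa\in\{0,1\}$, so that $e'=2\delta-2\kappa$. Let $Q$ be the quadratic form on $M$. We show:

(a) $\dim M-m_1\le\delta-\kappa$.

Take a standard basis $v_1,\dots,v_a,(v_0),v_{-a},\dots,v_{-1}$ of $M$. Put $v=v_{-1}$ and $c=a-1+\kappa$. Since the simple root coordinates of $y$ are nonzero,
$$y^cv\in k^*v_0+\langle v_1,\dots,v_a\rangle\quad(\kappa=1),\qquad y^cv\in k^*v_{-a}+k^*v_a+\langle v_1,\dots,v_{a-1}\rangle\quad(\kappa=0).$$
Hence $Q(y^cv)\ne0$ and $Q(y^iv)=0$ for $i>c$.

Regard $Q$ as a $\Gamma$-invariant linear form on the symmetric tensors in $M\otimes M$. Symmetric power series $\Phi(z_1,z_2)$ act on these tensors. By invariance, the linear form $\Phi\mapsto Q(\Phi\cdot v\otimes v)$ vanishes on the multiples of $F$. The substitution $(z_1,z_2)\mapsto(z,\bar z)$ identifies $k[[z_1+z_2,z_1z_2]]/(F)$ with $k[[z\bar z]]$. We obtain a continuous linear form $\omega$ on $k[[z\bar z]]$ such that
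$$Q(f(y)v)=\omega(f\bar f),\qquad(f(y)v,v)=\omega(f+\bar f).$$
In particular, $\omega$ is nonzero on $(z\bar z)^c$ and zero on all higher powers.

Put $j=2c+1-\delta$, a positive odd integer. Then
$$z^j+\bar z^j=(z+\bar z)(z^{j-1}+z^{j-2}\bar z+\dots+\bar z^{j-1}).$$
The second factor has order $j-1$, because $j$ is odd and $\bar z\equiv z\pmod{z^2}$. So $z^j+\bar z^j$ has order $2c$, and it is $(z\bar z)^c$ times a unit of $k[[z\bar z]]$. It follows that $(y^jv,v)\ne0$. Thus $m_1\ge j+1=2a+2\kappa-\delta$, which proves (a).

Since $m>2\delta-2\kappa$, we deduce from (a) and 4.5(b),(c) that
$$\dim Z_{U_P}(y)\le m+\delta-\kappa+\lfloor m/2\rfloor<2m.$$
This contradicts 4.5(a) and completes the proof of Theorem 4.2.

## 5. Proof of Theorem 0.5

**5.1.** We may assume that $R$ is irreducible. We use two results from [L09, 3.2, 3.3, 3.5]:

(a) $\operatorname{Spr}_m(G)\subset\mathcal S_{p,1}(R)$ and $\operatorname{Spr}_a(G)\subset\mathcal S_{p,\infty}(R)$.

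(b) $\operatorname{Spr}_a(G)=\operatorname{Spr}_m(G)$ if $p\ne2$, or if $R$ has type $A_n$, $G_2$ or $E_6$.

In that paper, (a) is phrased in terms of subsystems spanned by a part of the extended Dynkin diagram, with root lattice of $p$-power index. The quotient of the lattices is cyclic on each irreducible component. So these subsystems have the form $R_t$ with $t\in\operatorname{Hom}(X,\mathbb Q_p/\mathbb Z_p)$.

Together with 3.6(a), statement (a) proves the theorem for $h=1,\infty$. In the cases listed in (b), all the sets in 3.6(a) then equal $\mathcal S_{p,1}(R)$, so the theorem holds for every $h$. Types $B,C,D$ with $p=2$ are covered by 4.2.

There remain $F_4,E_7,E_8$ with $p=2$ and $h\ge2$. By 3.6(a), it is enough to show:

(c) *For these three types, $\mathcal S_{2,\infty}(R)=\mathcal S_{2,2}(R)$.*

**5.2.** Call a root system *saturated* if $\mathcal S_{2,\infty}=\mathcal S_{2,1}$ for it. Types $A_n$ and $E_6$ are saturated by 5.1(b). By 4.2, so are $B_n$ for $n\le5$ and $D_n$ for $n\le9$. Indeed, the inequality $\mu_{i+1}>\nu_i+e'$ forces $n\ge2e'+2$.

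Let $E=j_{W_t}^W(E')$, where $t:\mathbb ZR\to(\mathbb Q_2/\mathbb Z_2)^h$ and $E'\in\mathcal S(R_t)$. Let $A$ be the image of $t$, a finite $2$-group. If $A$ is generated by two elements, it embeds in $(\mathbb Q_2/\mathbb Z_2)^2$, and so $E\in\mathcal S_{2,2}(R)$.

Otherwise $\operatorname{Hom}(A,\mathbb Z/2)$ is a subspace of dimension $\ge3$ of $\operatorname{Hom}(\mathbb ZR,\mathbb Z/2)$. We claim that it contains an element $s$ with $R_s$ saturated.

*Type $E_7$.* Any $s\ne0$ will do. The components of a proper subsystem have type $A$, type $D_n$ with $n\le6$, or type $E_6$.

*Type $F_4$.* The homomorphisms vanishing on all long roots form a plane in the four-dimensional space $\operatorname{Hom}(\mathbb ZR,\mathbb Z/2)$. This plane meets our subspace nontrivially. Its nonzero elements $s$ have $R_s$ of type $B_4$.

*Type $E_8$.* Identify $\operatorname{Hom}(\mathbb ZR,\mathbb Z/2)$ with $\mathbb ZR/2\mathbb ZR$, which carries the quadratic form $(v,v)/2\bmod2$. A subspace of dimension $\ge3$ contains a nonzero singular vector $s$. Such a vector is represented by a lattice vector of norm $4$, and $R_s$ has type $D_8$.

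This proves the claim. Now $R_t\subset R_s$, and $j_{W_t}^{W_s}(E')$ lies in $\mathcal S_{2,\infty}(R_s)=\mathcal S_{2,1}(R_s)$. By 0.4(a), $E\in\mathcal S_{2,2}(R)$. This proves 5.1(c) and Theorem 0.5.

## 6. Strata for an elliptic curve

**6.1.** Let $J=\operatorname{Pic}^0(\mathcal E)$, and let $F$ be its formal group law. The Fourier transform identifies finite length sheaves on $J$ with semistable vector bundles of degree $0$ on $\mathcal E$. It takes convolution to tensor product, and global sections to the fibre at the origin [O71], [Mu81], [FGL]. The Tannaka group of this category is therefore $\Delta\times\Gamma$, where $\Delta$ is diagonalizable with character group $J(k)$.

A $G$-bundle is semistable of degree $0$ if and only if it has a reduction to $B$ of degree $0$; see [F16], and [F21] for positive characteristic. So these bundles correspond to the conjugacy classes of homomorphisms $\Delta\times\Gamma\to G$ which factor through a Borel subgroup. Automorphism groups correspond to centralizers.

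As in 3.5, such a homomorphism $x$ is conjugate to a pair $(s,u)$, with $s\in\operatorname{Hom}(X,J(k))$ and $u\in\mathcal N_F(G_s)$. Let $C$ be the $G_s$-class of $u$. The pair $(s,C)$ is unique up to the normalizer of $T$. We define
$$\rho_x=j_{W_s}^W(E_C).$$
By 0.3 and 3.2(a), $\dim\operatorname{Aut}(x)=r+2d_C=r+2b_{\rho_x}$.

**6.2.** Let $D$ be the torsion subgroup of $J(k)$. Every $R_s$ equals $R_{s'}$ for some $s'\in\operatorname{Hom}(X,D)$. To see this, write the image of $s$ as $A\oplus\mathbb Z^m$ with $A$ finite. Then map $\mathbb Z^m$ to a cyclic subgroup of $D$ of large prime order, killing no nonzero projection of a root.

By 0.5 we have $\operatorname{Spr}_F(G_s)=\mathcal S_{D'}(R_s)$, where

- $D'=0$ if $p=0$;
- $D'=\mathbb Q_p/\mathbb Z_p$ if $\mathcal E$ is ordinary;
- $D'=(\mathbb Q_p/\mathbb Z_p)^2$ if $\mathcal E$ is supersingular.

In each case $D\times D'\cong(\mathbb Q/\mathbb Z)^2$: the height of $F$ makes up exactly for the missing $p$-torsion of $J(k)$. By 0.4(a), the set of all $\rho_x$ is $\mathcal S_{(\mathbb Q/\mathbb Z)^2}(R)$.

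**6.3.** Assume that $G$ is semisimple, and let $x=(s,u)$. If $R_s$ has rank $<r$, it lies in the root system of a proper Levi subgroup $L$. Then $\rho_x=j_{W_L}^W(\rho_x^L)$. Only finitely many $s$ have $R_s$ of rank $r$, and by 0.3 each of them accounts for finitely many bundles. So a stratum which is not induced is rigid.

Conversely, let $\rho=j_{W_L}^W(\rho^L_x)$, where $L\ne G$ and $x=(s,u)$ is an $L$-bundle. The homomorphisms $s':X\to J(k)$ vanishing on $X\cap\mathbb QR_L$ form an abelian variety of positive dimension. For $s'$ in a dense open subset we have $R_{s+s'}=R_s\cap R_L$. The $G$-bundles $(s+s',u)$ then lie in the stratum of $\rho$, and they fall into infinitely many isomorphism classes. This completes the proof of Theorem 0.7.

**6.4.** Let $R$ be irreducible. We show that every stratum is seen on the unipotent bundles of some supersingular curve:
$$\mathcal S_{(\mathbb Q/\mathbb Z)^2}(R)=\bigcup_q\mathcal S_{q,2}(R),\tag{a}$$
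where $q$ runs over the primes.

Only the inclusion $\subset$ needs proof. Let $t:\mathbb ZR\to(\mathbb Q/\mathbb Z)^2$, and write $\mathbb ZR/\mathbb ZR_t=A\oplus\mathbb Z^m$ with $A$ finite.

Suppose that $A$ is a $q$-group. Define $t'$ to agree with $t$ on $A$, and to send every nonzero projection of a root in $\mathbb Z^m$ to an element of $q$-power order $>|A|$. Then $t'$ takes values in $(\mathbb Q_q/\mathbb Z_q)^2$, and $R_{t'}=R_t$.

By the Borel–de Siebenthal list of closed subsystems, the only other case is $A_5A_2A_1\subset E_8$. There $\mathbb ZR/\mathbb ZR_t=\mathbb Z/6$, so the representations obtained lie in $\mathcal S_{\mathbb Q/\mathbb Z}(R)$. This set equals $\bigcup_q\mathcal S_{q,1}(R)$ by [L15, 1.5(j)]. This proves (a).

**6.5.** By 6.4(a) and 4.2, the strata in types $C_n,B_n,D_n$ correspond to the bipartitions of excess $(4,4)$, $(2,6)$, $(0,8)$ respectively.

For the exceptional types, 6.4(a), §5 and the lists in [L15, 1.5], [L09, 3.5] give the following numbers.

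| | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|
| strata of $G$ | 6 | 20 | 21 | 46 | 75 |
| strata for $\mathcal E$ | 6 | 22 | 21 | 47 | 77 |

Write $d_b$ for a representation of degree $d$ with $b$-invariant $b$. The additional representations are $15_7$ in type $E_7$, and $50_8$, $700_{16}$ in type $E_8$; see the end of [L09, 3.5].

Among the proper Levi subgroups of groups of type $E$, only $E_7\subset E_8$ has an additional stratum. The stratum induced from it has $b=7$, which is not the $b$-invariant of any entry for $E_8$ in [L23, 2.5]. By 0.7, the rigid strata for $\mathcal E$ are therefore as follows.

*Type $E_6$.* The four listed in [L23, 2.5].

*Type $E_7$.* The nine listed there, and $15_7$.

*Type $E_8$.* The twenty-one listed there, and $50_8$, $700_{16}$.
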